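\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Log}{\mathrm{Log}}

\title{HOMOLOGICAL MIRROR SYMMETRY FOR FRAMED WEINSTEIN MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

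\begin{document}
\maketitle

\begin{abstract}
We classify the Weinstein subdomains of affine hypersurfaces, up to raising the degree and applying Dehn twists in vanishing cycles. Every Weinstein domain with stably trivial tangent bundle occurs, and the framing is the only invariant of the embedding. We deduce that the wrapped Fukaya category of any such domain of dimension $2n$ is a localization of the category of coherent sheaves on the stack $[\{x_1\cdots x_{n+1}=0\}/\mu_d^{n+1}]$ for large $d$. This presentation is stably unique up to monodromy, and it is compatible with automorphisms. In real dimension at most six, the results apply to every Weinstein domain with $c_1=0$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and Background}

Very affine hypersurfaces are among the best understood examples of homological mirror symmetry. Put $N=n+1$ and consider
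\[
H_d=\{z_1^d+\dots+z_N^d=1\}\subset(\CC^*)^N,\qquad Z_d=[\{x_1\cdots x_N=0\}/\mu_d^N].
\]
The first space is a finite cover of the $n$-dimensional pair of pants, and the second is the toric boundary of $[\mathbb{A}^N/\mu_d^N]$. A special case of the theorem of Gammage and Shende \cite{GS} (see also \cite{Zhou,GPS3,LP}) is an equivalence
\begin{equation}\label{eq:hms}
\WW(H_d)\simeq\Coh(Z_d).
\end{equation}
Following conjectures of Auroux \cite{Auroux}, Gammage and Jeffs \cite{GJ} study how equivalences of this kind interact with geometric functors. For instance, they match a Viterbo restriction functor with restriction to an open subset of the mirror. They propose such compatibilities as a way of singling out one mirror equivalence among many.

This suggests two questions. Which Weinstein manifolds can be reached from \eqref{eq:hms} by Viterbo restriction? How much does the resulting description of their Fukaya categories depend on choices? A subdomain of a hypersurface must have stably trivial tangent bundle. We show that there is no other obstruction and that, once a framing is fixed, the only remaining choice is algebraic monodromy. Thus the single family \eqref{eq:hms} accounts for the wrapped Fukaya categories of all framed Weinstein manifolds of finite type.

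Several earlier results point in this direction. Stein domains are Runge domains in affine varieties of uncontrolled codimension \cite{DLS}. Weinstein domains admit Lefschetz fibrations \cite{GP}, which makes their wrapped categories quotients of directed ones. Lazarev \cite{Lazarev} uses handle attachments to build domains containing any given finite collection of subdomains, and Ganatra and Siegel \cite{GaSi} obstruct embeddings between divisor complements. Gayet \cite{Gayet} finds every closed hypersurface of $\RR^{n+1}$ as a Lagrangian in projective hypersurfaces of high degree. For plane curve singularities, Portilla Cuadrado and Salter \cite{PS} show that monodromy and vanishing cycles are governed by a framing. Our uniqueness theorem is a stable analogue of their result in every dimension.

\subsection{Statement of Results}

A \textit{framing} of a Weinstein domain $X$ is a homotopy class of trivializations of the complex vector bundle $TX\oplus\CC$. One exists exactly when $TX$ is stably trivial, and for $\dim X\le 6$ this means $c_1(X)=0$. A smooth hypersurface $M=\{p=0\}\subset\CC^N$ is framed by $dp$.

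Write $M_d=\{\sum z_i^d=1\}\subset\CC^N$ for the Fermat Milnor fiber, and $G_d$ for its monodromy group, which is generated by Dehn twists in vanishing cycles. Adding a small multiple of $\sum z_i^d$ to $p$, for $d>\deg p$, turns an embedding $\iota$ into $M$ into a $G_d$-orbit $s_d(\iota)$ of embeddings into $M_d$. We call this orbit the \textit{stabilization} of $\iota$. An embedding is \textit{regular} if, up to Weinstein homotopy, it is the inclusion of a sublevel set. Precise definitions are given in \S\ref{sec:notation} and \S\ref{sec:stab}.

\begin{thmA}[Theorem \ref{thm:geometric}]
Let $X$ be a Weinstein domain of dimension $2n\ge2$.
\begin{enumerate}
\item Every framing of $X$ is induced by a regular embedding $X\to M_d$, for all large $d$.
\item Two regular embeddings $\iota:X\to M$ and $\iota':X\to M'$ into smooth hypersurfaces of $\CC^{n+1}$ induce the same framing if and only if $s_d(\iota)=s_d(\iota')$ for all large $d$.
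\end{enumerate}
\end{thmA}

The Milnor fiber $M_d$ is itself a subdomain of $H_d$ (Lemma \ref{lem:translate}). A representative of $s_d(\iota)$ therefore gives, through \eqref{eq:hms} and Viterbo restriction, a functor $Q_\iota:\Coh(Z_d)\to\WW(X)$. Write $\KK_\iota$ for its kernel.

\begin{thmB}[Theorem \ref{thm:mirror}]
Let $X$ be a framed Weinstein domain of dimension $2n\ge2$. Let $\iota,\iota'$ be regular embeddings into smooth hypersurfaces of $\CC^{n+1}$ which induce its framing. For all large $d$:
\begin{enumerate}
\item The subcategory $\KK_\iota$ is split-generated by finitely many objects, and $Q_\iota$ induces an equivalence
\[
\Coh(Z_d)/\KK_\iota\simeq\WW(X).
\]
\item There is an autoequivalence of $\Coh(Z_d)$, mirror to a product of Dehn twists and their inverses, which carries $\KK_\iota$ to $\KK_{\iota'}$.
\item Any given framing-preserving Weinstein automorphism of $X$ is induced by an autoequivalence of $\Coh(Z_d)$ of the same kind which preserves $\KK_\iota$.
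\end{enumerate}
\end{thmB}

Theorem A also answers a stable form of Donaldson's question \cite{Donaldson} of which Lagrangian spheres are vanishing cycles. A regular Lagrangian sphere in an affine hypersurface becomes a vanishing cycle after stabilization exactly when an obstruction in $\pi_n(U)$ vanishes. In particular, it always does so when $n$ is even (Corollary \ref{cor:spheres}).

\begin{remark}
Our proof gives no bound on $d$ and no formula for the generators of $\KK_\iota$. These generators need not be the sheaves supported on a closed subset. The mirror of $X$ is thus a noncommutative open subset of $Z_d$, and we do not claim that it is a scheme or a stack. We also make no uniqueness claim for exact embeddings which are not regular.
\end{remark}

\subsection{Notation and Terminology}\label{sec:notation}

\subsubsection{$A$-side Definitions}

Weinstein domains and homotopies are as in \cite{CE}. For Liouville domains $X,M$ of the same dimension, $\Emb(X,M)$ denotes the set of isotopy classes of exact symplectic embeddings of $X$ into the completion of $M$. Conjugating by the Liouville flows extends an embedding to any compact part of the completion of $X$, so these classes can be composed. A Liouville homotopy identifies completions \cite[Proposition 11.8]{CE}. Classes can therefore be \textit{transported} along homotopies of $X$ and of $M$, and the result depends only on the homotopy class of the path.

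A class is \textit{regular} if it is obtained from the inclusion of a regular sublevel set by transport along Weinstein homotopies of $X$ and $M$. A \textit{Weinstein automorphism} of $X$ is an element of $\Emb(X,X)$ given by a diffeomorphism $h$ together with a Weinstein homotopy from the given structure to its pullback under $h$.

A \textit{potential} on a compact complex manifold with boundary is a strictly plurisubharmonic function which has the boundary as its regular maximal level set. A \textit{Stein domain} is such a manifold admitting a potential. Potentials form a convex set, so its Liouville structure is defined up to contractible choice. We write $\fW(J,\phi)$ for the Weinstein structure of a Morse potential $\phi$. After shrinking $X$ slightly, we may assume that it is a sublevel set in a larger Stein manifold, and $\OO(X)$ denotes the holomorphic functions on the latter.

A smooth hypersurface $M=\{p=0\}\subset\CC^N$, where $0$ is a regular value of the polynomial $p$, is regarded as the Stein domain $M\cap\{|z|\le R\}$ for large $R$. For hypersurfaces in $(\CC^*)^N$ we use the potential $|\Log\,z|^2$ instead. In both cases the framing is $(v,\zeta)\mapsto v+\zeta\nu$, where $dp(\nu)=1$. The ambient tangent bundle is trivialized by the $\partial_{z_i}$ in the first case and by the $z_i\partial_{z_i}$ in the second.

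\subsubsection{$B$-side Definitions}

All categories are $\CC$-linear, $\ZZ$-graded, pretriangulated and split-closed, and quotients are split-closed as well. We write $\Coh$ for the bounded dg derived category of coherent sheaves. The grading and orientation data for $\WW(X)$ are those of the stable polarization $\RR^N\subset\CC^N$ given by the framing. For $H_d$ these are the data used in \eqref{eq:hms}. For the comparison of the various Liouville structures on $H_d$, see \cite[\S 3.2]{GJ}.

\subsection{Summary of Methods}

A Weinstein domain of dimension $2n$ retracts to a set of real dimension $n$, and such a set is subcritical in $\CC^{n+1}$. General position therefore embeds a neighborhood of it as a piece of a complex hypersurface, even in one-parameter families. If this piece is polynomially convex, the Oka--Weil theorem makes it part of an algebraic hypersurface, and convexity makes it a Weinstein subdomain.

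The main step is to achieve polynomial convexity (Proposition \ref{prop:graphs}). For smooth totally real submanifolds of dimension less than the ambient complex dimension, generic convexity is due to Forstneri\v{c} and Rosay \cite{FR} and to L{\o}w and Wold \cite{LW}; see also \cite{AW}, and \cite{VZ} for polyhedra. Our argument is related to theirs, but it uses only $C^0$-small perturbations in the normal direction. It thus applies to singular sets, preserves complex hypersurfaces, and works with parameters. Uniqueness also requires us to vary the complex structure on $X$, which we do using the work of Cieliebak and Eliashberg \cite{CE}.

\section{Stein Domains}

\subsection{Results from Stein geometry}

We use the following results. In (S1), functions are considered up to increasing reparametrization of the target, which does not change gradient lines.

\begin{enumerate}
\item[(S1)] \cite[Theorem 1.1 and Chapters 13, 15]{CE}
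\begin{enumerate}
\item A Weinstein structure with function $\phi$ is homotopic, with fixed function, to some $\fW(J,\phi)$.
\item A Weinstein homotopy with functions $\phi_t$ starting at $\fW(J,\phi_0)$ is homotopic, with fixed functions and fixed initial point, to a path $\fW(h_t^*J,\phi_t)$, where $h_t$ is a diffeotopy.
\item A Weinstein homotopy with fixed function from $\fW(J_0,\phi)$ to $\fW(J_1,\phi)$ is homotopic, with fixed endpoints, to a path $\fW(J_t,\phi)$.
\end{enumerate}
\item[(S2)] (Surrounding a stable disk \cite[\S 8.2]{CE}.) Let $\phi$ be a Morse potential and $W=\{\phi\le a\}$. Suppose that $\{a\le\phi\le b\}$ contains exactly one critical point, lying in its interior, with stable disk $\Delta$. Let $U$ be a neighborhood of $\Delta$ and $V$ a neighborhood of $W\cup\Delta$. Then $\phi$ can be deformed, keeping its critical points and changing its level sets only within $U\cap\{a<\phi<b\}$, so that some regular sublevel set is a neighborhood of $W\cup\Delta$ contained in $V$. We use this construction in compact families, as in the proof of the parametric existence theorem \cite[Theorem 13.6]{CE}.
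\item[(S3)] \cite{SW} Let $A_0\subset A$ be compact subsets of a Stein manifold $Y$. Suppose that $A$ is $\OO(Y)$-convex and that $A\setminus A_0$ lies in a totally real submanifold. Then every continuous function on $A$ which is holomorphic near $A_0$ is a uniform limit of elements of $\OO(Y)$.
\item[(S4)] \cite{Hamilton} Let $X^-$ be a regular sublevel set of a potential, contained in the interior of $(X,J)$. If $J'$ is a complex structure sufficiently $C^\infty$-close to $J$, there is a holomorphic embedding $(X^-,J')\to(X,J)$ which is $C^\infty$-close to the inclusion.
\item[(S5)] \cite{EG,Gromov,Kolaric} Let $Y$ be Stein with $\dim Y<N$. The map $F\mapsto dF$, from holomorphic immersions $Y\to\CC^N$ to continuous complex-linear monomorphisms $TY\to Y\times\CC^N$, is a weak homotopy equivalence.
\end{enumerate}

\subsection{Convex subdomains}

A \textit{convex subdomain} of a Stein domain $M$ is an $\OO(M)$-convex Stein domain of the same dimension in the interior of $M$.

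\begin{lemma}\label{lem:subdomain}
A convex subdomain $D\subset M$ determines a regular class in $\Emb(D,M)$. These classes are compatible with composition. They are also compatible with transport under continuous or $C^\infty$-small deformations of the pair.
\end{lemma}
\begin{proof}
Extend a potential $\rho$ of $D$ to a neighborhood of the closure of a small open set $U\supset D$, so that $D=\{\rho\le0\}$. By convexity there is a strictly plurisubharmonic function $\sigma$ on $M$ which is negative on $D$ and positive outside $U$ \cite[Theorem 5.1.6]{Hormander}. For large $A$, take the regularized maximum of $\rho$ and $A\sigma$ on $U$, and extend it by $A\sigma$. Then take a second regularized maximum with $B(\phi-c)$. Here $\phi$ is a potential on $M$, the constant $c$ is slightly less than $\max\phi$, and $B$ is large.

The result is a potential $\psi$ on $M$ which equals $\rho$ near $D$, with $D=\{\psi\le0\}$ and with $0$ a regular value. Potentials having $D$ as their regular $0$-sublevel set form a convex set, so the class of the inclusion is well defined. It is regular, since a generic path of potentials is a Weinstein homotopy.

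Choosing $\rho$ adapted to a smaller convex subdomain gives compatibility with composition. The same $\sigma$, $A$ and $B$ serve for all nearby pairs, which gives compatibility with transport.
\end{proof}

There is a converse.

\begin{lemma}\label{lem:straighten}
Let $X$ be a Weinstein domain with function $\phi$, let $M$ be a Stein domain, and let $\iota\in\Emb(X,M)$ be regular. Then there are a homotopy with fixed function from $X$ to a structure $\fW(J,\phi)$, and a biholomorphism from $(X,J)$ onto a convex subdomain of $M$ which represents the transport of $\iota$.
\end{lemma}
\begin{proof}
Apply (S1b) to the Weinstein homotopy of $M$ in the definition of regularity. Up to diffeotopy, this realizes the sublevel set as a sublevel set $X'$ of a potential on $M$, hence as a convex subdomain. The homotopy with fixed function supplied by (S1b) restricts to $X'$. So $\iota$ is the transport of the class of $X'\subset M$ along a Weinstein homotopy from $X'$ to $X$.

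Now apply (S1b) to this last homotopy. It becomes a path which, up to diffeotopy, changes only the potential on $X'$, followed by a homotopy with fixed function. The class of Lemma \ref{lem:subdomain} does not depend on the potential.
\end{proof}

\subsection{Cores}

The skeleton of a Morse potential is not obviously holomorphically convex, so we construct a substitute for it.

\begin{definition}
A \textit{retract} of a Stein domain $X$ is a sublevel set $\{\psi\le c\}$ in its interior, where $\psi$ is a potential and $c$ exceeds all critical values of $\psi$. A \textit{core} of $X$ is a compact set $K$ such that:
\begin{enumerate}
\item $K=\bigcap D^i$ for retracts $D^i$ with $D^{i+1}\subset\operatorname{int}D^i$;
\item $\OO(X)$ is dense in $C(K)$;
\item $K\times K$ has zero $(2n+1)$-dimensional Hausdorff measure.
\end{enumerate}
\end{definition}

Retracts and cores are $\OO(X)$-convex. A retract $D$ is Weinstein homotopic to $X$, and we use the inclusion to identify $\Emb(D,M)$ with $\Emb(X,M)$, and framings of $D$ with framings of $X$.

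\begin{proposition}\label{prop:cores}
Let $(J_t,\phi_t)$, $t\in[0,1]$, be a smooth family of Stein structures on $X$, with each $\phi_t$ a Morse potential with distinct critical values. Then there are continuous families of retracts $D^i_t$, with $D^{i+1}_t\subset\operatorname{int}D^i_t$, such that $\bigcap_iD^i_t$ is a core of $(X,J_t)$ for every $t$. In particular, every Stein domain has a core.
\end{proposition}
\begin{proof}
Fix a dense sequence $g_1,g_2,\dots$ in $C(X)$ and a Riemannian metric. It suffices to construct $D^i_t$ with two properties:
\begin{itemize}
\item $D^i_t\times D^i_t$ is covered by sets for which $\sum(\operatorname{diam})^{2n+1}<1/i$;
\item for each $l\le i$ there is $h\in\OO(X,J_t)$ with $|h-g_l|<1/i$ on $D^i_t$.
\end{itemize}
Suppose that $D^{i-1}_t$ has been constructed, as a sublevel set of a family of Morse potentials with distinct critical values.

The skeleton of such a potential is compact and is a finite union of submanifolds of dimension at most $n$. Let $U_t$ be the image of $X$ under the backward Liouville flow for a long time $T$. For large $T$ it lies in the interior of $D^{i-1}_t$ and has the first property. By compactness, one $T$ serves for all $t$.

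Apply (S2) to the critical points in order of increasing value, changing level sets only in the interior of $U_t$. The Liouville field continues to point outward along $\partial U_t$, so all stable disks remain in the interior of $U_t$. We may therefore keep the successive surrounding sublevel sets there too.

We claim that these sublevel sets can also be given the second property. Suppose that the current one, $W$, has it; initially $W$ is empty. Let $\Delta$ be the next stable disk. It is isotropic, hence totally real, and $W\cup\Delta$ is $\OO(X)$-convex by (S2). If $|h-g_l|<1/i$ on $W$, interpolate from $h$ to $g_l$ along $\Delta$ just outside $W$, preserving this inequality. By (S3), the inequality then holds on $W\cup\Delta$ for some new $h\in\OO(X,J_t)$.

The inequality persists on a neighborhood $V$ of $W\cup\Delta$. By (S4) and the Oka--Weil theorem, it can be achieved on the same neighborhood for all nearby $t$. So by compactness, any sufficiently thin family of surrounding sets has the second property. We take $D^i_t$ to be the last of these sublevel sets.
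\end{proof}

\section{Convex Embeddings}

\subsection{Hulls of graphs}

Write $\widehat A$ for the polynomial hull of a compact set $A\subset\CC^m$. We recall three standard facts.
\begin{enumerate}
\item[(H1)] If $\widehat A$ lies in an open set $\Omega$, then so does the hull of some compact neighborhood of $A$.
\item[(H2)] If $E$ is finite, then the hull of $A\cup E$ is $\widehat A\cup E$.
\item[(H3)] (Oka--Weil) A function $f$ holomorphic near $\widehat A$ is a uniform limit of polynomials on $\widehat A$. In particular, $\max_{\widehat A}|f|=\max_A|f|$.
\end{enumerate}

In this subsection, $U$ is an open subset of a Stein manifold $Y$, $\DD\subset\CC$ is an open disk about $0$, and $\Psi:U\times\DD\to\Omega$ is a biholomorphism onto an open subset of $\CC^m$. We use $(x,\zeta)\in U\times\DD$ as coordinates on $\Omega$. For $S\subset U$ and $g:S\to\DD$, put
\[
\Gamma_g(S)=\{\Psi(x,g(x)):x\in S\}.
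\]

\begin{lemma}\label{lem:hull}
Let $C\subset U$ be compact and $\OO(U)$-convex, and let $g\in\OO(U)$ satisfy $g(C)\subset\DD$. If the hull of $\Gamma_g(C)$ lies in $\Omega$, then $\Gamma_g(C)$ is polynomially convex.
\end{lemma}
\begin{proof}
Apply (H3) to $\zeta-g(x)$ and to the functions $h(x)$ with $h\in\OO(U)$.
\end{proof}

\begin{proposition}\label{prop:graphs}
Let $K\subset U$ be compact, with $\OO(Y)$ dense in $C(K)$. Then the functions $g\in C(K,\DD)$ for which the hull of $\Gamma_g(K)$ lies in $\Omega$ form an open dense set. In particular, they include elements of $\OO(Y)$ which are arbitrarily small on $K$.
\end{proposition}
\begin{proof}
Embed $Y$ in a real vector space. We prove the following statement by induction on $k\ge-1$.
\begin{quote}
Let $S\subset K$ be a compact set lying in a finite union of affine $k$-planes, and let $A$ be a compact set with $\widehat A\subset\Omega$. Then the $g\in C(K,\DD)$ for which $A\cup\Gamma_g(S)$ has hull in $\Omega$ form an open dense set.
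\end{quote}
The proposition is the case $S=K$, $A=\emptyset$. For $k=-1$ the set $S$ is empty and there is nothing to prove. Openness always follows from (H1). To prove density, fix $g_0\in C(K,\DD)$.

\textit{Step 1: cutting into small pieces.} By (H1), (H2) and compactness of $\Gamma_{g_0}(K)^m$, there is $\delta>0$ with the following property: the union of $A$ with any $m$ closed balls of radius $\delta$, centered on $\Gamma_{g_0}(K)$, has hull in $\Omega$.

Choose a fine cubical grid, none of whose hyperplanes contains one of the given $k$-planes. Let $S'$ be the intersection of $S$ with these hyperplanes, so that $S'$ lies in finitely many $(k-1)$-planes. Then $S\setminus S'$ is the disjoint union of finitely many sets $S_i$, its intersections with the open cubes. If the grid is fine enough, each $\Gamma_{g_0}(\overline{S_i})$ lies in the interior of one of the balls above, which we call $B_i$. We consider only functions so close to $g_0$ that this remains true. For a set $I$ of at most $m$ indices, put $A_I=A\cup\bigcup_{i\in I}B_i$.

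\textit{Step 2: the walls.} There are finitely many sets $A_I$. By induction we can choose $g_1\in\OO(Y)$, arbitrarily close to $g_0$ on $K$, such that every $A_I\cup\Gamma_{g_1}(S')$ has hull in $\Omega$. By (H1), there are a compact neighborhood $S''$ of $S'$ in $S$ and an arbitrarily small $r>0$ such that
\begin{equation}\label{eq:walls}
A_I\cup\Gamma_g(S'')\text{ has hull in }\Omega\quad\text{whenever }|I|\le m\text{ and }|g-g_1|<r\text{ on }K.
\end{equation}
The sets $Q_i=S_i\setminus\operatorname{int}_SS''$ are compact and disjoint. Decreasing $r$, we may assume that $\Psi(x,\zeta)$ is defined and lies in $B_i$ whenever $x\in Q_i$ and $|\zeta-g_1(x)|\le r$.

\textit{Step 3: the pieces.} The function $\zeta-g_1(x)$ is holomorphic near the ball $B_i$. Choose a polynomial $q_i$ which differs from it by less than $r$ on $B_i$. Any $m+1$ polynomials define a map $\CC^m\to\CC^{m+1}$ whose image has measure zero. After adding generic small constants, we may therefore assume that no $m+1$ of the $q_i$ have a common zero.

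By Rouch\'e's theorem, for each $x\in Q_i$ the function $q_i(\Psi(x,\cdot))$ has exactly one zero $g(x)$ with $|g(x)-g_1(x)|<r$, and this zero depends continuously on $x$. Extend $g$ continuously from $\bigcup Q_i$ to $K$, keeping $|g-g_1|<r$. Then $\Gamma_g(Q_i)\subset B_i\cap\{q_i=0\}$.

\textit{Step 4: separation.} Let $y\notin\Omega$ and put $I=\{i:q_i(y)=0\}$, so that $|I|\le m$. By \eqref{eq:walls}, there is a polynomial $h$ with $|h(y)|>1$ and $|h|<1$ on $A_I\cup\Gamma_g(S'')$. The polynomial $h^l\prod_{i\notin I}q_i$ vanishes on $\Gamma_g(Q_i)$ for $i\notin I$. As $l\to\infty$, it tends uniformly to zero on the rest of $A\cup\Gamma_g(S)$, and it tends to infinity at $y$. So $y$ is not in the hull.
\end{proof}

\subsection{Existence and uniqueness}

\begin{definition}
A \textit{convex embedding} of an $n$-dimensional Stein domain $D$ is a pair $(e,f)$. Here $e$ is a holomorphic embedding of a neighborhood of $D$ into $\CC^N$ with $e(D)$ polynomially convex, and $f$ is a holomorphic function near $e(D)$ with $f\circ e=0$ and $df\ne0$. It is \textit{polynomial} if $f$ is a polynomial.
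\end{definition}

A convex embedding induces a framing of $D$. There is a holomorphic field $\nu$ along $e$ with $df(\nu)=1$, and $\Psi(x,\zeta)=e(x)+\zeta\nu(x)$ gives coordinates near $e(D)$ as in the previous subsection. By Lemma \ref{lem:hull}, a convex embedding restricts to a convex embedding of any convex subdomain.

\begin{lemma}\label{lem:stability}
Let $(e,f)$ be a convex embedding. If $f'$ is sufficiently close to $f$ on a fixed neighborhood of $e(D)$, there is a convex embedding $(e',f')$ with $e'$ close to $e$, depending continuously on $f'$. Consequently:
\begin{enumerate}
\item every convex embedding can be perturbed to a polynomial one;
\item a path of convex embeddings with polynomial endpoints can be perturbed, with fixed endpoints, to a path of polynomial convex embeddings of bounded degree.
\end{enumerate}
\end{lemma}
\begin{proof}
In the coordinates $\Psi$, the zero set of $f'$ is the graph of a small holomorphic function defined on a fixed neighborhood of $D$. The part of this graph over $D$ is polynomially convex by (H1) and Lemma \ref{lem:hull}.

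By (H1) and (H3), $f$ is a limit of polynomials on a neighborhood of $e(D)$, which gives (1). Along a path, all these neighborhoods can be chosen of uniform size, by compactness. To obtain (2), approximate at the interior points of a fine subdivision and interpolate linearly.
\end{proof}

\begin{proposition}\label{prop:existence}
Let $K=\bigcap D^i$ be a core of a Stein domain $X$, and let $\tau$ be a framing. For large $i$, the retract $D^i$ has a polynomial convex embedding inducing $\tau$.
\end{proposition}
\begin{proof}
By (S5) there are a holomorphic immersion $F:X\to\CC^N$ and a continuous transverse field $\nu$ such that $(dF,\nu)$ represents $\tau$. Since $\OO(X)$ is dense in $C(K)$, we can replace $\nu$ by a holomorphic field which is close to it on $K$, and hence transverse near $K$.

Fix a holomorphic embedding $j:X\to\CC^L$, and consider $F+a\circ j$ for linear maps $a:\CC^L\to\CC^N$. For $x\ne x'$, the equation
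\begin{equation}\label{eq:double}
F(x)+a(j(x))=F(x')+a(j(x'))
\end{equation}
defines an affine space of maps $a$ of real codimension $2n+2$, depending smoothly on $(x,x')$. Since $K\times K$ has zero $(2n+1)$-dimensional measure, almost every $a$ satisfies none of these equations with $x,x'\in K$. Taking $a$ small, we may assume that $F$ is injective on $K$.

Now $\Psi(x,\zeta)=F(x)+\zeta\nu(x)$ is an open embedding of $U\times\DD$, for a small neighborhood $U$ of $K$ and a small disk $\DD$. Proposition \ref{prop:graphs} gives $g\in\OO(X)$ such that $\Gamma_g(K)$ has hull in the image of $\Psi$. By (H1), the same is true of $\Gamma_g(D^i)$ for large $i$. By Lemma \ref{lem:hull},
\[
e(x)=\Psi(x,g(x)),\qquad f=\zeta-g(x)
\]
is a convex embedding of $D^i$. Scaling $g$ to zero shows that it induces $\tau$. Finally, apply Lemma \ref{lem:stability}.
\end{proof}

\begin{proposition}\label{prop:path}
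Suppose that two polynomial convex embeddings $(e_0,p_0)$ and $(e_1,p_1)$ of a Stein domain $X$ induce the same framing. Then their restrictions to some retract are joined by a path of polynomial convex embeddings of bounded degree.
\end{proposition}
\begin{proof}
Choose a core $K$, and holomorphic fields $\nu_0,\nu_1$ with $dp_i(\nu_i)=1$. By (S5), a homotopy between the framings can be deformed, with fixed endpoints, to one of the form $(dF_s,\nu_s)$. Here $F_s$ is a path of holomorphic immersions from $e_0$ to $e_1$, and $\nu_s$ is continuous.

Approximating on $K\times[0,1]$, and correcting linearly at the endpoints, we may take $\nu_s$ holomorphic in $x$. Using Bernstein polynomials, we may take both $F_s$ and $\nu_s$ polynomial in $s$. These changes preserve the endpoints, and transversality near $K$.

Next replace $F_s$ by $F_s+s(1-s)\,a\circ j$. The set $K\times K\times(0,1)$ has zero $(2n+2)$-dimensional measure. So the count following \eqref{eq:double} shows that, for a generic small $a$, every $F_s$ is injective on $K$. Hence
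\[
\Psi(x,s,\zeta)=(F_s(x)+\zeta\nu_s(x),\,s)
\]
is an open embedding $U\times V\times\DD\to\CC^{N+1}$, for small neighborhoods $U\supset K$ and $V\supset[0,1]$ and a small disk $\DD$. Write $\Psi_s$ for its slices and $\Omega_s\subset\CC^N$ for their images. After shrinking $U$ and $\DD$, we have $p_i\circ\Psi_i=\zeta\exp(u_i)$ for $i=0,1$, with $u_i$ holomorphic.

The sets $e_0(K)$ and $e_1(K)$ are polynomially convex. By (H1), there is $\eta>0$ such that the graph over $K$ of any function bounded by $\eta$ has hull in $\Omega_s$, whenever $s$ is within $\eta$ of an endpoint.

Holomorphic functions of $(x,s)$ are dense in $C(K\times[0,1])$. Proposition \ref{prop:graphs} therefore gives a holomorphic function $g(x,s)$, bounded by $\eta$ on $K\times[0,1]$, whose graph has hull in the image of $\Psi$. Each slice of this graph has hull in $\Omega_s$. Choose $\beta:[0,1]\to[0,1]$ which vanishes at the endpoints and equals $1$ on $[\eta,1-\eta]$, and put $g_s=\beta(s)g(\cdot,s)$. Then $g_0=g_1=0$, and the graph of $g_s$ over $K$ has hull in $\Omega_s$ for every $s$.

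By (H1) and compactness, the same holds over a retract $D$ sufficiently close to $K$. By Lemma \ref{lem:hull},
\[
e_s(x)=\Psi_s(x,g_s(x)),\qquad f_s\circ\Psi_s=(\zeta-g_s(x))\exp\big((1-s)u_0+su_1\big)
\]
is a path of convex embeddings of $D$ with the required endpoints. Apply Lemma \ref{lem:stability}.
\end{proof}

\subsection{Stabilization}\label{sec:stab}

Let $\UU_d$ be the space of polynomials $\epsilon\sum z_i^d+q$, with $\epsilon>0$ and $\deg q<d$, which have $0$ as a regular value. It is the complement of a discriminant of real codimension two in a convex set.

Over a compact subset of $\UU_d$, the critical points of $|z|^2$ on the hypersurfaces stay bounded. Indeed, at a critical point the gradient of $p$ is proportional to $\bar z$, so for large $z$ we would have $|\sum z_i\partial_ip|\ge c|z|^d$ with $c>0$. But Euler's identity gives $\sum z_i\partial_ip=O(|z|^{d-1})$ on $\{p=0\}$.

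Paths in $\UU_d$ therefore give Stein homotopies, and $\pi_1(\UU_d)$ acts on $\Emb(X,M_d)$, preserving framings and regularity. This is the action of the monodromy group $G_d$. It is generated by meridians of the discriminant, which act by Dehn twists in vanishing cycles \cite{Seidel}.

Let $(e,p)$ be a polynomial convex embedding of $D$, and let $d>\deg p$. The elements $p'\in\UU_d$ in a small ball about $p$ form a nonempty connected set. By Lemma \ref{lem:stability}, each of them realizes $D$ as a convex subdomain of $\{p'=0\}$. By Lemma \ref{lem:subdomain} and transport, we obtain a well-defined orbit of regular classes
\[
s_d(e,p)\in\Emb(D,M_d)/G_d.
\]
This orbit is compatible with restriction to convex subdomains. It is unchanged under small perturbations of $(e,p)$, and hence along paths of polynomial convex embeddings of degree less than $d$.

A smooth hypersurface $M=\{p=0\}$ has a tautological polynomial convex embedding. We define $s_d(\iota)$, for $\iota\in\Emb(X,M)$, by composing with its stabilization. When $\iota$ is represented by a convex subdomain, the two definitions agree. Two classes are \textit{stably equivalent} if their stabilizations agree for all large $d$.

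\begin{theorem}\label{thm:geometric}
Theorem A holds.
\end{theorem}
\begin{proof}
For (1), make $X$ Stein using (S1a). Propositions \ref{prop:cores} and \ref{prop:existence} give a polynomial convex embedding $(e,p)$ of a retract which induces the given framing. Any representative of $s_d(e,p)$ is as required.

For (2), stabilization and monodromy preserve framings, so stably equivalent embeddings induce the same framing. Conversely, suppose that $\iota$ and $\iota'$ both induce $\tau$. We may assume that the function $\phi$ on $X$ has distinct critical values.

By Lemma \ref{lem:straighten}, the two classes are represented by polynomial convex embeddings of $(X,J_0)$ and $(X,J_1)$. Both $\fW(J_0,\phi)$ and $\fW(J_1,\phi)$ are joined to the given Weinstein structure by homotopies with fixed function. By (S1c), the resulting path from the first to the second is homotopic to a Stein homotopy $\fW(J_t,\phi)$. We use transport along this path to identify the sets of embeddings for different $t$, and we choose $D^i_t$ as in Proposition \ref{prop:cores}.

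For each $t$ and all large $i$, Proposition \ref{prop:existence} gives a polynomial convex embedding of $D^i_t$ inducing $\tau$. Its stable equivalence class $\sigma_t$ is independent of $i$ and of the embedding. Indeed, any two choices restrict to a common $D^i_t$, where Proposition \ref{prop:path} applies. In particular, $\sigma_0$ is the class of $\iota$ and $\sigma_1$ is the class of $\iota'$. It remains to show that $\sigma_t$ is locally constant.

Fix $t_0$, and let $(e,p)$ be a polynomial convex embedding of $D^i_{t_0}$ inducing $\tau$. Choose a retract $X^-$ of $(X,J_{t_0})$ containing $D^i_{t_0}$ in its interior. For $t$ near $t_0$, (S4) gives a holomorphic embedding $\theta_t:(X^-,J_t)\to(X,J_{t_0})$ close to the inclusion. Then
\[
\theta_t(D^{i+1}_t)\subset\operatorname{int}D^i_{t_0},\qquad D^i_{t_0}\subset\theta_t(\operatorname{int}X^-).
\]
Since $D^{i+1}_t$ is $\OO(X,J_t)$-convex, its image is a convex subdomain of $D^i_{t_0}$. Thus $(e\circ\theta_t,p)$ is a polynomial convex embedding of $D^{i+1}_t$, and it represents $\sigma_t$. The subdomain $\theta_t(D^{i+1}_t)$ is a $C^\infty$-small deformation of $D^{i+1}_{t_0}$. By Lemma \ref{lem:subdomain} the two have the same class under transport, so $\sigma_t=\sigma_{t_0}$.
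\end{proof}

\section{Mirror Symmetry}

\subsection{From affine to very affine hypersurfaces}

Let $P_d$ be the simplex with vertices $0,de_1,\dots,de_N$. A polynomial with Newton polytope $P_d$ is \textit{nondegenerate} if its truncation to each face, including $P_d$ itself, has $0$ as a regular value on $(\CC^*)^N$. Such polynomials form a connected set which contains the equation of $H_d$.

Over a compact subset of this set, the critical points of $|\Log\,z|^2$ on the hypersurfaces remain in a compact subset of the torus. Otherwise, a sequence of them would converge to the toric stratum of a proper face. By nondegeneracy, the normalized logarithmic gradients would converge to a nonzero vector parallel to that face. The vectors $\Log\,z/|\Log\,z|$ would subconverge to a unit vector orthogonal to it. This is impossible, since the two are proportional at a critical point. Paths of nondegenerate polynomials therefore give Stein homotopies.

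\begin{lemma}\label{lem:translate}
There is a framing-preserving class $\kappa\in\Emb(M_d,H_d)$ with the following properties. If $\iota\in\Emb(X,M_d)$ is regular, then so is $\kappa\circ\iota$. For every $g\in G_d$ there is a product $\tilde g$ of Dehn twists in $H_d$ and their inverses with $\kappa\circ g=\tilde g\circ\kappa$.
\end{lemma}
\begin{proof}
Let $p=\epsilon\sum z_i^d+q$ range over a compact set of polynomials with $\epsilon>0$ and $\deg q<d$. Put $p^a(z)=p(z_1-a,\dots,z_N-a)$ for real $a\gg0$.

We claim that $p^a$ is nondegenerate along every proper face of $P_d$. On faces not containing the origin, its truncation is a partial sum of $\epsilon\sum z_i^d$. The other proper faces correspond to setting $z_i=0$ for $i$ in a nonempty set $I$. After substituting $z=aw$ and dividing by $\epsilon a^d$, this truncation converges as $a\to\infty$ to
\[
(-1)^d|I|+\sum_{i\notin I}(w_i-1)^d.
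\]
The zero set of the limit is empty, or smooth and transverse to the hyperplane at infinity. This is an open condition, which proves the claim.

So $p^a$ is nondegenerate when $p\in\UU_d$. For $a>R$, the translate of $\{p=0\}\cap\{|z|\le R\}$ is a convex subdomain of $\{p^a=0\}\cap(\CC^*)^N$. It lies in the region where all $\operatorname{Re}z_i>0$, and there the frames $\partial_{z_i}$ and $z_i\partial_{z_i}$ are homotopic. Take $p$ to be the equation of $M_d$ and transport to $H_d$ along a fixed path. This defines $\kappa$, which does not change when $a$ is increased. The statement about regularity follows from Lemmas \ref{lem:straighten} and \ref{lem:subdomain}.

Finally, apply the construction to a disk bounding a meridian of the discriminant, together with its connecting path. For large $a$, the translated family has a single node, lying in the torus, and is otherwise nondegenerate. Its monodromy is a Dehn twist, and Lemma \ref{lem:subdomain} shows that $\kappa$ intertwines the two monodromies.
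\end{proof}

\subsection{The mirror presentation}

We use the following result of Ganatra, Pardon and Shende \cite[Proposition 11.2]{GPS2}. If $X$ is a sublevel set of a Weinstein domain $H$, then Viterbo restriction $\WW(H)\to\WW(X)$ is the quotient by the cocores of the handles outside $X$. The restriction functor is invariant under deformations of the pair of Liouville domains, so it depends only on the class in $\Emb(X,H)$.

\begin{theorem}\label{thm:mirror}
Theorem B holds.
\end{theorem}
\begin{proof}
Let $\iota_d$ be a representative of $s_d(\iota)$. By definition, $Q_\iota$ is the equivalence \eqref{eq:hms} followed by Viterbo restriction along $\kappa\circ\iota_d$. This class is regular and induces the given framing, by Lemma \ref{lem:translate}. So (1) follows from the result just quoted.

For (2), Theorem \ref{thm:geometric} gives $g\in G_d$ with $\iota'_d=g\circ\iota_d$, once $d$ is large. Hence
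\[
\kappa\circ\iota'_d=\tilde g\circ\kappa\circ\iota_d.
\]
The symplectomorphism $\tilde g$ is the monodromy of a family of framed hypersurfaces. It therefore acts on $\WW(H_d)$, and it carries one kernel to the other.

For (3), let $\psi$ be the automorphism. The class $\iota\circ\psi$ is regular and induces the same framing as $\iota$. So for large $d$ there is $g\in G_d$ with $g\circ\iota_d=\iota_d\circ\psi$. Then $\tilde g$ preserves $\KK_\iota$. On the quotient it induces the action of $\psi$, for some lift of $\psi$ to the grading and orientation data.
\end{proof}

Since Dehn twists act by spherical twists \cite{Seidel}, the autoequivalences in Theorem B are compositions of spherical twists of $\Coh(Z_d)$ and their inverses.

\begin{remark}
The cup functor considered in \cite{Auroux,GJ} also descends. Under \eqref{eq:hms}, the functor $\cup:\WW(H_d)\to\WW((\CC^*)^N,H_d)$ is mirror to pushforward along $i:Z_d\to[\mathbb{A}^N/\mu_d^N]$ \cite{GS}. Shrinking the stop from $H_d$ to $X$ kills the linking disks of the discarded handles \cite{GPS2}, and these are the images of their cocores under $\cup$. So
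\[
\WW((\CC^*)^N,X)\simeq\Coh([\mathbb{A}^N/\mu_d^N])/\langle i_*\KK_\iota\rangle,
\]
and $i_*$ induces a functor from $\WW(X)$ to this category.
\end{remark}

\section{Lagrangian Submanifolds}

\subsection{Vanishing cycles}

Following \cite{EGL}, call a closed Lagrangian $L\subset M$ \textit{regular} if it is the image of the zero section under a regular embedding of a disk cotangent bundle of $L$.

The sphere $S^n\subset\RR^N$ has a standard stable framing, whose complexification frames $T^*S^n$. A parametrized Lagrangian sphere $L$ in a smooth hypersurface $M$ inherits a second framing from $M$. Their difference is a class $\theta(L)\in\pi_n(U)$, a group which is $\ZZ$ for odd $n$ and zero for even $n$.

The vanishing of $\theta(L)$ does not depend on the parametrization. Indeed, a reflection changes the standard framing by a constant matrix. An orientation-preserving diffeomorphism changes it by the clutching class of the stable tangent bundle of the associated twisted sphere, and this bundle is trivial \cite[Theorem 3.1]{KM}.

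\begin{corollary}\label{cor:spheres}
Let $L$ be a regular Lagrangian sphere in a smooth hypersurface of $\CC^{n+1}$. Then $\theta(L)=0$ if and only if, for all large $d$, the stabilization of $L$ is Hamiltonian isotopic to a vanishing cycle in $M_d$.
\end{corollary}
\begin{proof}
In Morse coordinates at a node, the vanishing cycle is the real sphere in a quadric, so it has $\theta=0$. Stabilization and exact isotopy preserve $\theta$, which proves one direction.

Conversely, let $V$ be the real sphere in the quadric $M_2$. If $\theta(L)=0$, then Theorem \ref{thm:geometric}, applied to the disk cotangent bundle of $S^n$, shows that $L$ and $V$ have the same stabilization for large $d$. The stabilization of $V$ is the vanishing cycle of $\{\sum z_i^2+\epsilon\sum z_i^d=c\}$ as $c\to0$. Finally, the set of vanishing cycles is invariant under $G_d$.
\end{proof}

By Theorem A(1), every value of $\theta$ occurs, so the hypothesis cannot be dropped for odd $n$. For projective varieties without stabilization, Donaldson's question has a negative answer by work of Greer \cite{Greer}.

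\subsection{An Example}

Let $L$ be a closed connected $n$-manifold with a real stable framing, for instance any closed oriented $3$-manifold. Give $T^*L$ the complexified framing. Its wrapped Fukaya category is the category of perfect modules over chains on the based loop space of $L$ \cite{Abouzaid,GPS3}. By Theorem B, this category is a localization of $\Coh(Z_d)$ for large $d$. In particular, for every closed oriented hyperbolic $3$-manifold $L$ we have
\[
\mathrm{Perf}\,\CC[\pi_1L]\simeq\Coh\big([\{x_1x_2x_3x_4=0\}/\mu_d^4]\big)/\KK
\]
for some $d$ and some finitely generated subcategory $\KK$.

A diffeomorphism of $L$ which preserves the complexified framing gives a framing-preserving Weinstein automorphism of $T^*L$. It is therefore realized by algebraic monodromy after stabilization. For $L=T^n$ with its invariant framing, every element of $\mathrm{GL}_n(\ZZ)$ qualifies, and the group is finitely generated. So for large $d$ there is a Lagrangian torus in $M_d$ on which products of Dehn twists realize all of $\mathrm{GL}_n(\ZZ)$. On the mirror, $\Coh(\mathbb{G}_m^n)$ is a quotient of $\Coh(Z_d)$. Up to a shift and translation by a $2$-torsion point, each monomial automorphism of $\mathbb{G}_m^n$ is induced by a composition of spherical twists of $\Coh(Z_d)$ and their inverses.

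\end{document}
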